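\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}

\title[Linear independence measures for the series of Erd\H{o}s and Kac]{Linear independence measures for the divisor function series of Erd\H{o}s and Kac}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha_k=\sum_{n\geq 1}\sigma_k(n)/n!$, where $\sigma_k(n)=\sum_{d\mid n}d^k$. We prove unconditionally that $1,\alpha_1,\alpha_2,\ldots$ are linearly independent over $\mathbb{Q}$, with an effective measure of linear independence. For odd $k$ the measure is quasi-polynomial. This last fact comes from a lower bound for the factorial series of an arbitrary quasimodular form of level one, which is optimal up to the constant in the exponent.
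\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a positive integer, write $\sigma_k(n)=\sum_{d\mid n}d^k$, and set
\begin{align*}
\alpha_k:=\sum_{n\geq 1}\frac{\sigma_k(n)}{n!}.
\end{align*}
A conjecture of Erd\H{o}s and Kac \cite{EK1954} predicts that none of these numbers is rational. The cases $k=1,2$ date from the 1950s \cite{Erd1952,EK1954}. Schlage-Puchta \cite{SP2006} and Friedlander, Luca, and Stoiciu \cite{FLS2007} settled $k=3$, and deduced the general case from conjectures on prime tuples. Pratt \cite{Pra2023} settled $k=4$ by combining sieves with exponential sums. Assuming Schinzel's Hypothesis $H$, Deajim and Siksek \cite{DS2011} showed that $1,\alpha_1,\ldots,\alpha_{50}$ are linearly independent over $\mathbb{Q}$.

We prove the linear independence of the whole sequence, with no hypothesis and in a quantitative form.

\begin{theorem}\label{thm:main}
The numbers $1,\alpha_1,\alpha_2,\ldots$ are linearly independent over $\mathbb{Q}$. More precisely, let $K\geq 1$ and $H\geq 3$, and let $h_0,\ldots,h_K$ be integers, not all zero, of absolute value at most $H$. Then
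\begin{align}\label{eq:all k}
|h_0+h_1\alpha_1+\cdots+h_K\alpha_K|\geq \exp\Big(-\exp\big(C\sqrt{\log H\log\log H}\big)\Big).
\end{align}
If $h_k=0$ for every even $k\geq 2$, then
\begin{align}\label{eq:odd k}
|h_0+h_1\alpha_1+\cdots+h_K\alpha_K|\geq \exp\Big(-C\frac{(\log H)^4}{(\log\log H)^3}\Big).
\end{align}
The constant $C$ is effectively computable and depends only on $K$.
\end{theorem}

The two inequalities have different proofs, and each is a special case of a more general result. The first concerns the entire functions
\begin{align*}
f_{k,\ell}(z)=\sum_{n\geq 1}\frac{n^\ell\sigma_k(n)}{n!}z^n,
\end{align*}
which Pratt put forward as examples of $E$-functions having no useful differential equation.

\begin{theorem}\label{thm:all k}
Let $z=2/b$, where $b$ is a non-zero integer, and let $K\geq 1$ and $H\geq 3$. Let $h,h',h_{k,\ell}$ be integers of absolute value at most $H$, with the $h_{k,\ell}$ not all zero. Then
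\begin{align*}
\Big|h+h'e^z+\sum_{k=1}^K\sum_{\ell=0}^K h_{k,\ell}f_{k,\ell}(z)\Big|\geq \exp\Big(-\exp\big(C\sqrt{\log H\log\log H}\big)\Big),
\end{align*}
where $C=C(K,z)$ is effectively computable.
\end{theorem}

Since $e^z$ is irrational, it follows that $1$, $e^z$, and all the numbers $f_{k,\ell}(z)$ with $k\geq 1$, $\ell\geq 0$ are linearly independent over $\mathbb{Q}$.

The second result involves the Eisenstein series
\begin{gather*}
E_2=1-24\sum_{n\geq 1}\sigma_1(n)q^n,\qquad E_4=1+240\sum_{n\geq 1}\sigma_3(n)q^n,\\
E_6=1-504\sum_{n\geq 1}\sigma_5(n)q^n.
\end{gather*}
These are algebraically independent, so a quasimodular form $F\in\mathbb{Z}[E_2,E_4,E_6]$ (we allow mixed weights) has a total degree and a height as a polynomial in them. The height is the largest absolute value of a coefficient of this polynomial.

\begin{theorem}\label{thm:modular}
Let $z=2/b$, where $b$ is a non-zero integer, and let $D\geq 2$ be an integer. If $F=\sum_{n\geq 0}a(n)q^n$ is a non-zero element of $\mathbb{Z}[E_2,E_4,E_6]$ of degree at most $D$ and height at most $D^D$, then
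\begin{align*}
\Big|\sum_{n\geq 0}\frac{a(n)}{n!}z^n\Big|\geq \exp(-CD^4\log D),
\end{align*}
where $C=C(z)$ is effectively computable. Conversely, for every sufficiently large $D$ there is such an $F$ for which the left-hand side is at most $\exp(-\frac17D^4\log D)$.
\end{theorem}

For instance, $\sum_{n\geq 1}\tau(n)/n!$ is irrational, where $\tau$ is Ramanujan's function, and it has a measure of the shape \eqref{eq:odd k}.

Several of our ideas have antecedents. Both proofs follow the pattern of Siegel's method \cite{Sie1949}, in which an auxiliary construction is played against a zero estimate. Tao and Ter\"av\"ainen \cite{TT2025} cancelled the initial terms of a tail against dilated copies of the tail in their proof that $\sum\omega(n)/2^n$ is irrational. We also recall an online announcement, in 2026, of a computer-verified proof that each $\alpha_k$ is irrational, using finite differences of dilated tails and mean values in progressions. We have not been able to check that work and do not rely on it, but we claim no priority for those two ideas or for the irrationality of an individual $\alpha_k$. The factorial congruence behind Theorem \ref{thm:modular} is modelled on the proof of the Lindemann--Weierstrass theorem by Beukers, B\'ezivin, and Robba \cite{BBR1990}, and the accompanying zero estimate is deduced from that of Nesterenko \cite{Nes1996}.

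Our results stop short of what one expects to be true. We do not prove that any $\alpha_k$ is transcendental, or that it has a finite irrationality exponent. Nor can we prove \eqref{eq:odd k} for even $k$, where $\sum\sigma_k(n)q^n$ is not quasimodular.

Section \ref{sec:notation} fixes notation and quotes two lemmas. In section \ref{sec:outline} we reduce the theorems to five propositions. The first is proved there, and each of the other four has a section of its own.

\section{Notation and background}\label{sec:notation}

Throughout, $z=2/b$ is fixed, so that $0<|z|\leq 2$. The choice $b=2$ gives $z=1$. Constants implied by $\ll$ and $O(\cdot)$ may depend on $z$ and $K$, as may the meaning of ``sufficiently large.'' All of them are effectively computable.

The letter $p$ denotes a prime. An integer is $y$-smooth if it has no prime factor exceeding $y$, and $\Psi(t,y)$ counts the $y$-smooth positive integers up to $t$. We put $g_0(n)=1$ and
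\begin{align*}
g_k(n)=\frac{\sigma_k(n)}{n^k}=\sum_{d\mid n}d^{-k}\qquad(k\geq 1).
\end{align*}
Each $g_k$ is multiplicative, and $1\leq g_k(n)\leq 1+\log n$.

For a formal power series $G$ in $q$, we let $\ord G$ be its order of vanishing at $q=0$. We let $\|G\|_X$ be the sum of the absolute values of its coefficients of index at most $X$, so that $\|G_1G_2\|_X\leq\|G_1\|_X\|G_2\|_X$. With $\theta=q\,\frac{d}{dq}$, Ramanujan's equations read
\begin{align}\label{eq:ramanujan}
\theta E_2=\frac{E_2^2-E_4}{12},\qquad \theta E_4=\frac{E_2E_4-E_6}{3},\qquad \theta E_6=\frac{E_2E_6-E_4^2}{2}.
\end{align}

Apart from the elementary prime number estimates of Chebyshev and Mertens, we need two results. The first is a standard consequence of the pigeonhole principle \cite[Lemma 2.9.1]{BG2006}.

\begin{lemma}[Siegel's lemma]\label{lem:siegel}
Consider a system of at most $n/2$ homogeneous linear equations in $n$ unknowns, whose coefficients are integers of absolute value at most $B$, where $B\geq 1$. It has a non-zero integer solution whose entries have absolute value at most $nB$.
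\end{lemma}

The second is \cite[Theorem 3]{Nes1996}; see also \cite[Chapter 3, Theorem 2.3]{NP2001}. It is not needed for Theorem \ref{thm:all k}.

\begin{lemma}[Nesterenko's multiplicity estimate]\label{lem:nesterenko}
Let $A$ be a non-zero complex polynomial in four variables of total degree at most $L$, where $L\geq 1$. Then $\ord A(q,E_2,E_4,E_6)\leq cL^4$, where $c$ is an effective absolute constant.
\end{lemma}

In particular, $q,E_2,E_4,E_6$ are algebraically independent over $\mathbb{C}$.

\section{Outline of the proof}\label{sec:outline}

Given a sequence of integers $(a(n))_{n\geq 0}$ of polynomial growth, we define
\begin{align*}
\Lambda=\sum_{n\geq 0}\frac{a(n)}{n!}z^n,\qquad
U_n=\frac{n!}{z^n}\sum_{\nu=0}^n\frac{a(\nu)}{\nu!}z^\nu,\qquad
T_n=\sum_{j\geq 1}\frac{a(n+j)z^j}{(n+1)\cdots(n+j)}.
\end{align*}
Both arguments start from the classical observation that, when $\Lambda$ is very small, the tails $T_n$ are close to rationals of small denominator.

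\begin{proposition}[Heads and tails]\label{prop:tails}
For every $n\geq 0$ we have
\begin{align}\label{eq:head plus tail}
U_n+T_n=n!\,z^{-n}\Lambda.
\end{align}
For any $X\geq 1$, the numbers $U_n$ with $n\leq X$ have a common denominator which is a power of $2$ not exceeding $2X$.
\end{proposition}

\begin{proof}
The identity is immediate from the definitions. Moreover,
\begin{align}\label{eq:Un}
U_n=\sum_{j=0}^n\frac{j!}{z^j}\binom nj a(n-j).
\end{align}
Choose an integer $t$ with $X<2^t\leq 2X$. The exponent of $2$ in $j!$ is $j$ minus the sum of the binary digits of $j$, and this is at least $j-t$ if $j\leq X$. Hence $2^tj!\,z^{-j}$ is an integer for $j\leq X$.
\end{proof}

\subsection*{Arbitrary $k$}
In the setting of Theorem \ref{thm:all k} we take $a(0)=h+h'$ and
\begin{align}\label{eq:a}
a(n)=\sum_{k=0}^KP_k(n)g_k(n)\qquad(n\geq 1),
\end{align}
where $P_0=h'$ and $P_k(n)=\sum_\ell h_{k,\ell}n^{k+\ell}$ for $k\geq 1$. Then $\Lambda$ is the linear form we wish to bound. Each $P_k$ has degree at most $2K$ and height at most $H$, and $P_k\neq 0$ for some $k\geq 1$.

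We look for an integer combination of tails which is small but not zero. If $u$ is highly divisible, then $g_k(u/d+j)=g_k(j)g_k(u/(dj)+1)$, and the unpredictable second factor depends on $d$ and $j$ only through their product. We therefore want a set of dilations $d$ for which there are few products $dj$. The quality of \eqref{eq:all k} is governed by the least common multiple of this set.

\begin{lemma}[An almost invariant set of dilations]\label{lem:dilations}
For every integer $y\geq 3$ there is a non-empty finite set $\mathcal{D}$ of $y$-smooth positive integers such that
\begin{align*}
|\{dj:d\in\mathcal{D},\ 1\leq j\leq y\}|\leq 6|\mathcal{D}|\qquad\text{and}\qquad \log\lcm\mathcal{D}\ll y\log y.
\end{align*}
\end{lemma}

Let $J_0=J_0(K,z)$ be sufficiently large, and let $J$ be the least integer $\geq J_0$ with $J^2\log J\geq\log H$. Put $I=24(K+1)J$, let $\mathcal{D}$ be given by Lemma \ref{lem:dilations} with $y=2I$, and define
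\begin{align*}
W=((8I)!)^2\lcm\mathcal{D},\qquad N=W^{100K}.
\end{align*}
Then $J\log J\leq\log W\ll J\log J$, and
\begin{align}\label{eq:parameters}
H\leq W^J,\qquad I|\mathcal{D}|\leq W\leq N^{1/100},\qquad I\leq\log N\ll\sqrt{\log H\log\log H}.
\end{align}
Let $\mathcal{N}$ be the set of multiples of $W$ in $[N,2N]$. For an integer vector $\mathbf{c}=(c_{d,i})$, indexed by $d\in\mathcal{D}$ and $0\leq i<I$, we put
\begin{align*}
S(u)=\sum_{d\in\mathcal{D}}\sum_{0\leq i<I}c_{d,i}T_{u/d+i}\qquad(u\in\mathcal{N}).
\end{align*}
We call $\mathbf{c}$ \emph{admissible} if it is non-zero and $|c_{d,i}|\leq W^{3J}$ for all $d$ and $i$.

\begin{proposition}[Some combination of tails is small]\label{prop:small}
There is an admissible $\mathbf{c}$ such that $|S(u)|\leq N^{-J/2}$ for every $u\in\mathcal{N}$.
\end{proposition}

\begin{proposition}[No combination of tails is too small]\label{prop:not small}
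For every admissible $\mathbf{c}$ there is a $u\in\mathcal{N}$ such that $|S(u)|\geq N^{-5I}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:all k} assuming Lemma \ref{lem:dilations} and Propositions \ref{prop:small} and \ref{prop:not small}]
By \eqref{eq:parameters} it is enough to show that $|\Lambda|>e^{-N^2}$. Suppose otherwise, and take $\mathbf{c}$ from Proposition \ref{prop:small}. For $n\leq 3N$, the identity \eqref{eq:head plus tail} gives $|U_n+T_n|\leq(3N|b|)^{3N}e^{-N^2}\leq e^{-N}$. So for every $u\in\mathcal{N}$ we have
\begin{align*}
\Big|S(u)+\sum_{d,i}c_{d,i}U_{u/d+i}\Big|\leq W^{3J+1}e^{-N}<N^{-5I}.
\end{align*}
The sum over $d$ and $i$ therefore has absolute value at most $2N^{-J/2}$. By Proposition \ref{prop:tails} it is a rational number with denominator at most $6N$, so it vanishes. Thus $|S(u)|<N^{-5I}$ for every $u\in\mathcal{N}$, contrary to Proposition \ref{prop:not small}.
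\end{proof}

\subsection*{Quasimodular forms}
Now let $F=\sum a(n)q^n$ be as in Theorem \ref{thm:modular}. After enlarging $C$, we may assume that $D$ is sufficiently large. Here we work with the formal power series
\begin{align*}
U=\sum_{n\geq 0}U_nq^n.
\end{align*}
We shall see that $U$ is transcendental over $\mathbb{C}(q,E_2,E_4,E_6)$, but that modulo any odd integer it becomes a polynomial in these four series. Define
\begin{align*}
m=12\cdot 500^3,\qquad r=500mD,\qquad M=\prod_{3\leq p\leq r/m}p^{\lfloor r/p\rfloor-m}.
\end{align*}
The estimates of Chebyshev and Mertens give
\begin{align}\label{eq:size of M}
\log M=r\log r+O(r).
\end{align}
Let $\mathcal{B}$ be the set of polynomials $B(Y)\in\mathbb{Z}[q,E_2,E_4,E_6][Y]$ which have degree at most $r$ in $q$, at most $mD$ in each of $E_2,E_4,E_6$, and at most $m$ in $Y$. The height of $B$ is its height as a polynomial in five variables.

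\begin{proposition}[A relation modulo $M$]\label{prop:congruence}
There is a non-zero $B\in\mathcal{B}$ of height at most $M^{1/4}$ such that every coefficient of the power series $B(U)$ lies in $M\mathbb{Z}[\frac12]$.
\end{proposition}

\begin{proposition}[Upper bound for the order of vanishing]\label{prop:order}
There is an effective absolute constant $C_1\geq 1$ such that $\ord B(U)\leq C_1r^4$ for every non-zero $B\in\mathcal{B}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:modular} assuming Propositions \ref{prop:congruence} and \ref{prop:order}]
For $X\geq 1$, each of $\|E_2\|_X$, $\|E_4\|_X$, $\|E_6\|_X$ is at most $1+504\zeta(5)X^6\leq(3X)^6$. Hence
\begin{align*}
\|F\|_X\leq(D+1)^3D^D(3X)^{6D}\leq(3DX)^{6D}.
\end{align*}
If $X\geq 6D$ and $n\leq X$, then $(n+j)^{6D}\leq X^{6D}e^j$, and so
\begin{align}\label{eq:tail bound}
|T_n|\leq(3DX)^{6D}\sum_{j\geq 1}\frac{(2e)^j}{j!}\leq X^{12D}.
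\end{align}

Take $X=C_1r^4$, so that $3X\leq r^5$. We claim that $|\Lambda|>(|b|X)^{-X}$, which gives the lower bound in the theorem. Suppose not. Then \eqref{eq:head plus tail} and \eqref{eq:tail bound} give $|U_n|\leq X^{12D}+1$ for $n\leq X$, whence $\|U\|_X\leq X^{13D}\leq r^{65D}$. Let $B$ be as in Proposition \ref{prop:congruence}. It has $O(r^4)$ monomials, so
\begin{align*}
\|B(U)\|_X\ll r^4M^{1/4}(3X)^{18mD}r^{65mD}\leq r^4M^{1/4}r^{155mD}=r^4M^{1/4}r^{0.31r}.
\end{align*}
By \eqref{eq:size of M} we obtain $\|B(U)\|_X<M(2X)^{-m}$. On the other hand, the coefficients of $B(U)$ of index at most $X$ lie in $M\mathbb{Z}[\frac12]$, and by Proposition \ref{prop:tails} their denominators are at most $(2X)^m$. As $M$ is odd, they must all be zero. This contradicts Proposition \ref{prop:order}.

For the converse, consider the polynomials $F$ of degree at most $D$ whose coefficients lie in $\{0,1,\ldots,D^D\}$. There are more than $D^{D^4/6}+1$ of them. Each has $|\Lambda|\leq|a(0)|+|T_0|\leq 2(6D)^{12D}$, by \eqref{eq:tail bound} with $X=6D$. The difference of some two of them therefore has $|\Lambda|\leq 4(6D)^{12D}D^{-D^4/6}\leq D^{-D^4/7}$.
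\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $h_1,\ldots,h_K$ are not all zero. Then \eqref{eq:all k} is a case of Theorem \ref{thm:all k} with $z=1$.

For odd $k$, the series $\sum_{n\geq 1}\sigma_k(n)q^n$ is a rational multiple of $E_{k+1}-1$, where $E_{k+1}$ is the normalized Eisenstein series of weight $k+1$. It therefore lies in $\mathbb{Q}[E_2,E_4,E_6]$. So if $h_k=0$ for all even $k\geq 2$, there is a positive integer $w$, depending only on $K$, such that
\begin{align*}
F=w\Big(h_0+\sum_{k=1}^Kh_k\sum_{n\geq 1}\sigma_k(n)q^n\Big)
\end{align*}
lies in $\mathbb{Z}[E_2,E_4,E_6]$ and has degree $O(1)$ and height $O(H)$. Its coefficients at large primes show that $F\neq 0$. We obtain \eqref{eq:odd k} from Theorem \ref{thm:modular} with $z=1$ and a suitable $D\ll\log H/\log\log H$.
\end{proof}

Lemma \ref{lem:dilations} and Proposition \ref{prop:small} are proved in section \ref{sec:dilating}, and Proposition \ref{prop:not small} in section \ref{sec:means}. Sections \ref{sec:congruences} and \ref{sec:order}, which can be read independently of those two, contain the proofs of Propositions \ref{prop:congruence} and \ref{prop:order}.

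\section{Dilating the tails--the proof of Proposition \ref{prop:small}}\label{sec:dilating}

We first construct the set of dilations.

\begin{proof}[Proof of Lemma \ref{lem:dilations}]
Put $\beta=1/\log y$ and $Z=\prod_{p\leq y}(1-p^{-\beta})^{-1}$. Let $e_p$ be the largest integer with $p^{e_p}\leq\exp(2(\log y)^2)$, and let $Q=\prod_{p\leq y}p^{e_p}$. Chebyshev's estimate gives $\log Q\ll y\log y$. For $t\geq 1$ let $\mathcal{D}_t$ be the set of divisors of $Q$ not exceeding $t$. Since $p^{-\beta(e_p+1)}\leq y^{-2}$, we have
\begin{align*}
\int_1^\infty|\mathcal{D}_t|\,\beta t^{-\beta-1}\,dt=\sum_{d\mid Q}d^{-\beta}=Z\prod_{p\leq y}\big(1-p^{-\beta(e_p+1)}\big)\geq\frac Z2.
\end{align*}
Also
\begin{align*}
\int_1^\infty\Psi(yt,y)\,\beta t^{-\beta-1}\,dt\leq\sum_{n\text{ is }y\text{-smooth}}(n/y)^{-\beta}=eZ.
\end{align*}
As $e<3$, there is a $t\geq 1$ with $\Psi(yt,y)\leq 6|\mathcal{D}_t|$. Every product $dj$ with $d\in\mathcal{D}_t$ and $1\leq j\leq y$ is counted by $\Psi(yt,y)$, so we may take $\mathcal{D}=\mathcal{D}_t$.
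\end{proof}

Next we expand $S(u)$ in powers of $1/u$. Write $\mathcal{X}=\{dj:d\in\mathcal{D},\ 1\leq j\leq 2I\}$, so that $|\mathcal{X}|\leq 6|\mathcal{D}|$.

\begin{lemma}[Expansion of a combination of tails]\label{lem:expansion}
There are linear forms $L_{x,k,s}(\mathbf{c})$, indexed by $x\mid W$, $0\leq k\leq K$, and $-2K<s\leq 5I$, with the following properties.
\begin{enumerate}
\item[(i)] The coefficients of all the forms are rational, with a common denominator $\Delta\leq W^{2K+1}$. Those of $L_{x,k,s}$ have absolute value at most $HW^{s+2K+1}$.
\item[(ii)] If $s\leq J$ and $x\notin\mathcal{X}$, then $L_{x,k,s}$ is identically zero.
\item[(iii)] If $\mathbf{c}\neq 0$, then $L_{x,k,s}(\mathbf{c})\neq 0$ for some $x$, some $k\geq 1$, and some $s\leq 4I$.
\item[(iv)] If $\mathbf{c}$ is admissible and $u\in\mathcal{N}$, then
\begin{align*}
S(u)=\sum_{x,k,s}L_{x,k,s}(\mathbf{c})\,u^{-s}g_k(u/x+1)+O(N^{-9I/2}).
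\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in\mathcal{N}$, $d\in\mathcal{D}$, and $0\leq i<I$. With $n=u/d$ we have
\begin{align}\label{eq:shifted tail}
T_{n+i}=\sum_{j>i}\frac{a(n+j)z^{j-i}}{(n+i+1)\cdots(n+j)}.
\end{align}
Since $|z|/n\leq 2W/N\leq N^{-0.98}$, the terms with $j>8I$ contribute
\begin{align}\label{eq:far terms}
\ll H\sum_{j>8I}(2N+j)^{2K+1}N^{-0.98(j-I)}\ll N^{-6I}.
\end{align}
If $j\leq 8I$, then $dj\mid W$ and $j^2\mid n$. Hence $n+j$ is the product of the coprime integers $j$ and $n/j+1$. By \eqref{eq:a} and multiplicativity, the $j$th term of \eqref{eq:shifted tail} equals $\sum_{k=0}^K\rho_{d,i,j,k}(u)\,g_k(u/(dj)+1)$, where
\begin{align*}
\rho_{d,i,j,k}(u)=\frac{g_k(j)\,z^{j-i}P_k(u/d+j)}{(u/d+i+1)\cdots(u/d+j)}=\sum_{s\geq j-i-2K}\rho_{d,i,j,k,s}\,u^{-s}.
\end{align*}
The series on the right is the Laurent expansion of this rational function at infinity. We define
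\begin{align*}
L_{x,k,s}(\mathbf{c})=\sum_{\substack{d\in\mathcal{D},\ 0\leq i<I\\ i<j\leq 8I,\ dj=x}}c_{d,i}\,\rho_{d,i,j,k,s},
\end{align*}
and note that each $c_{d,i}$ occurs at most once in the sum.

The expansion of $(u/d+t)^{-1}=d/(u+dt)$ has integer coefficients when $t$ is an integer. So the denominator of $\rho_{d,i,j,k,s}$ divides $b^{8I}(dj)^{2K}$, and we may take $\Delta=|b|^{8I}W^{2K}$. The poles of $\rho_{d,i,j,k}$ lie inside the circle $|u|=W$. On that circle every factor of the denominator has modulus at least $2\geq|z|$, so $|\rho_{d,i,j,k}(u)|\leq HW^{2K+1}$ there. Cauchy's inequality gives
\begin{align}\label{eq:cauchy}
|\rho_{d,i,j,k,s}|\leq HW^{s+2K+1}
\end{align}
for all $s$, and this proves (i).

If $s\leq J$ and $\rho_{d,i,j,k,s}\neq 0$, then $j\leq s+i+2K\leq 2I$. This proves (ii).

For (iii), let $d$ be the least element of $\mathcal{D}$ for which some $c_{d,i}$ is non-zero, and let $i$ be the largest such index. Choose a prime $p\in(2I,4I]$ and an index $k\geq 1$ with $P_k\neq 0$, and put $x=dp$. Suppose that $x=d'j$ with $d'\in\mathcal{D}$. Since $d'$ is $2I$-smooth we have $p\mid j$, so $d'\leq d$. By the minimality of $d$, only $d'=d$ and $j=p$ contribute to $L_{x,k,s}(\mathbf{c})$. The first non-zero term in the expansion of $\rho_{d,i',p,k}$ has index $p-i'-\deg P_k$. Taking $s=p-i-\deg P_k$ and using the maximality of $i$, we find $L_{x,k,s}(\mathbf{c})=c_{d,i}\rho_{d,i,p,k,s}\neq 0$.

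Finally, \eqref{eq:parameters} and \eqref{eq:cauchy} show that, for $u\geq N$, discarding the terms with $s>5I$ changes $\rho_{d,i,j,k}(u)$ by at most $HW^{2K+1}(W/N)^{5I}\leq N^{-4.9I}$. We multiply this by $g_k(u/(dj)+1)\ll\log N$, sum over the $O(I)$ pairs $(j,k)$, and add \eqref{eq:far terms}. Since $\sum|c_{d,i}|\leq W^{3J+1}\leq N^{I/10}$, we obtain (iv).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Consider the equations
\begin{align*}
\Delta L_{x,k,s}(\mathbf{c})=0\qquad(x\in\mathcal{X},\ 0\leq k\leq K,\ -2K<s\leq J).
\end{align*}
There are $I|\mathcal{D}|$ unknowns and at most $6|\mathcal{D}|\cdot(K+1)\cdot 2J=I|\mathcal{D}|/2$ equations. By Lemma \ref{lem:expansion}(i) the coefficients are integers of absolute value at most $W^{2J+4K+2}$. Lemma \ref{lem:siegel} gives a non-zero integer solution with $|c_{d,i}|\leq W^{2J+4K+3}\leq W^{3J}$, which is therefore admissible.

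By Lemma \ref{lem:expansion}(ii), this solution has $L_{x,k,s}(\mathbf{c})=0$ whenever $s\leq J$. For $s>J$ and $u\in\mathcal{N}$ we have
\begin{align*}
|L_{x,k,s}(\mathbf{c})|u^{-s}\leq W^{3J+1}HW^{2K+1}(W/N)^s\leq W^{5J}(W/N)^J\leq N^{-0.94J}.
\end{align*}
There are $O(WI)$ triples $(x,k,s)$, so Lemma \ref{lem:expansion}(iv) gives $|S(u)|\leq N^{-J/2}$.
\end{proof}

\section{Means in arithmetic progressions--the proof of Proposition \ref{prop:not small}}\label{sec:means}

We must show that the functions $g_k(u/x+1)$ in Lemma \ref{lem:expansion}(iv) cannot cancel one another. We separate them by restricting $u$ to residue classes modulo primes a little larger than $W$.

\begin{lemma}[Independence of the divisor sums]\label{lem:independence}
Let $\mathcal{I}\subset[N,2N]$ be an interval of length $N^{1/2}$, and let
\begin{align*}
G(u)=\lambda_0+\sum_{x\mid W}\sum_{k=1}^K\lambda_{x,k}\,g_k(u/x+1),
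\end{align*}
with real coefficients. Let $\lambda$ be the largest of $|\lambda_0|$ and the $|\lambda_{x,k}|$. Then $|G(u)|\geq\lambda W^{-2K-1}$ for some $u\in\mathcal{N}\cap\mathcal{I}$.
\end{lemma}

\begin{proof}
Let $\delta$ be the maximum of $|G(u)|$ on $\mathcal{N}\cap\mathcal{I}$. Fix a prime $p\in(W,2^KW]$, and let $\mathbb{E}_v$ denote the average over those $u\in\mathcal{N}\cap\mathcal{I}$ with $u\equiv v\pmod p$. The number of such $u$ is $V\gg N^{1/2}W^{-2}$.

For $x\mid W$, the corresponding integers $n=u/x+1$ are $V$ consecutive terms of a progression with common difference $pW/x$. They are at most $3N$ and are coprime to $W/x$. All of them are divisible by $p$ if $v\equiv-x\pmod p$, and otherwise none is. Let $d$ be coprime to $W/x$. The proportion of these $n$ which are divisible by $d$ is
\begin{align*}
\frac1d+O\Big(\frac1V\Big)\quad\text{if }p\nmid d,\qquad\qquad \frac pd\,\mathbf{1}_{v\equiv-x\ (p)}+O\Big(\frac1V\Big)\quad\text{if }p\mid d.
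\end{align*}
We multiply by $d^{-k}$, sum over $d\leq 3N$, and extend the main terms to all $d$. The total error is $O(V^{-1}\log N+p/N)$, so for $1\leq k\leq K$ we get
\begin{align}\label{eq:mean}
\mathbb{E}_v\,g_k(u/x+1)=\gamma_{x,k}\big(1-p^{-k-1}+p^{-k}\mathbf{1}_{v\equiv-x\ (p)}\big)+O(W^3N^{-1/2}).
\end{align}
Here $\gamma_{x,k}=\sum_{(d,W/x)=1}d^{-k-1}$ lies in $[1,2]$ and does not depend on $p$.

The divisors of $W$ are distinct and non-zero modulo $p$. Hence, for each $x\mid W$,
\begin{align*}
\mathbb{E}_{-x}G-\mathbb{E}_0G=\sum_{k=1}^K\gamma_{x,k}\lambda_{x,k}\,p^{-k}+O(\lambda W^4N^{-1/2}).
\end{align*}
Writing $\eta=\delta+\lambda W^4N^{-1/2}$, we deduce that $\sum_k\gamma_{x,k}\lambda_{x,k}\,p^{K-k}\ll W^K\eta$. The left-hand side is a polynomial in $p$ of degree less than $K$, and by Bertrand's postulate there are at least $K$ choices for $p$. Lagrange interpolation at $K$ of them gives $\lambda_{x,k}\ll W^{2K-1}\eta$. From $|\mathbb{E}_0G|\leq\delta$ and \eqref{eq:mean} we then get $\lambda_0\ll W^{2K}\eta$. Altogether,
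\begin{align*}
\lambda\ll W^{2K}\delta+\lambda W^{2K+4}N^{-1/2}.
\end{align*}
Since $N^{1/2}=W^{50K}$ and $W$ is sufficiently large, it follows that $\lambda\leq W^{2K+1}\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:not small}]
Define Laurent polynomials
\begin{align*}
R_{x,k}(t)=\sum_sL_{x,k,s}(\mathbf{c})N^{-s}t^{-s},\qquad R_0(t)=\sum_{x\mid W}R_{x,0}(t).
\end{align*}
Let $\mathcal{F}$ be the family consisting of $R_0$ and the $R_{x,k}$ with $k\geq 1$. Let $\mu$ be the largest absolute value of a coefficient of a member of $\mathcal{F}$. Parts (i) and (iii) of Lemma \ref{lem:expansion} give
\begin{align}\label{eq:mu}
\mu\geq\Delta^{-1}N^{-4I}\geq N^{-4I-1}.
\end{align}

If $R\in\mathcal{F}$, then $t^{5I}R(t)$ is a polynomial of degree at most $6I$. We apply Lagrange interpolation to it at $6I+1$ equally spaced points running from $1$ to $3/2$. The denominators which occur have absolute value $(12I)^{-6I}\nu!\,(6I-\nu)!\geq e^{-O(I)}$, where $0\leq\nu\leq 6I$. So the coefficients of $R$ are at most $e^{O(I)}\max_{[1,3/2]}|R|$ in absolute value. As $W\geq(8I)!$, there is a point $t_0\in[1,3/2]$ with
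\begin{align*}
\max_{R\in\mathcal{F}}|R(t_0)|\geq\mu/W.
\end{align*}

Let $\mathcal{I}=[t_0N,t_0N+N^{1/2}]$. On $[1,2]$ every $R\in\mathcal{F}$ satisfies $R'(t)\ll\mu I^2\ll\mu W$, so $R(u/N)=R(t_0)+O(\mu WN^{-1/2})$ for $u\in\mathcal{I}$. The family $\mathcal{F}$ has $O(W)$ members. By Lemma \ref{lem:expansion}(iv) and \eqref{eq:mu}, every $u\in\mathcal{N}\cap\mathcal{I}$ therefore satisfies
\begin{align*}
S(u)=R_0(t_0)+\sum_{x\mid W}\sum_{k=1}^KR_{x,k}(t_0)\,g_k(u/x+1)+O(\mu N^{-1/3}).
\end{align*}
Lemma \ref{lem:independence} supplies such a $u$ for which the main term has absolute value at least $\mu W^{-2K-2}\geq\mu N^{-1/25}$. For this $u$ we have $|S(u)|\geq\mu/N\geq N^{-5I}$.
\end{proof}

\section{Factorial congruences--the proof of Proposition \ref{prop:congruence}}\label{sec:congruences}

We return to the setting of Theorem \ref{thm:modular}. For $j\geq 0$ put
\begin{align}\label{eq:Fj}
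F_j=\frac{(\theta+1)\cdots(\theta+j)}{j!}F=\sum_{n\geq 0}\binom{n+j}{j}a(n)q^n.
\end{align}
The second expression shows that $F_j\in\mathbb{Z}[[q]]$. The first, together with \eqref{eq:ramanujan}, shows that $F_j$ is a polynomial in $E_2,E_4,E_6$ with rational coefficients and degree at most $D+j$. By \eqref{eq:Un} we have
\begin{align}\label{eq:U series}
U=\sum_{j\geq 0}j!\,(q/z)^jF_j.
\end{align}

\begin{proof}[Proof of Proposition \ref{prop:congruence}]
Let $\mathcal{V}$ be the space of polynomials in $q,E_2,E_4,E_6$ with rational coefficients which have degree at most $2r$ in $q$ and total degree at most $2r$ in $E_2,E_4,E_6$. Since $r$ is large,
\begin{align*}
\dim\mathcal{V}=(2r+1)\binom{2r+3}{3}\leq 3r^4.
\end{align*}
Let $\Gamma=\mathcal{V}\cap\mathbb{Z}[[q]]$. Truncation at a high enough power of $q$ is injective on $\mathcal{V}$, and so embeds $\Gamma$ in some $\mathbb{Z}^n$. Thus $\Gamma$ is a free abelian group of rank at most $3r^4$, and
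\begin{align}\label{eq:index}
|\Gamma/M\Gamma|\leq M^{3r^4}.
\end{align}

For $0\leq i\leq m$, equation \eqref{eq:U series} gives
\begin{align*}
U^i=\sum_{j_1,\ldots,j_i\geq 0}j_1!\cdots j_i!\,(q/z)^{j_1+\cdots+j_i}F_{j_1}\cdots F_{j_i}.
\end{align*}
Let $U^{[i]}$ be the part of this sum with $j_1+\cdots+j_i<r$; in particular $U^{[0]}=1$. In each of the other terms, the exponent of a prime $p$ in $j_1!\cdots j_i!$ is at least
\begin{align*}
\lfloor j_1/p\rfloor+\cdots+\lfloor j_i/p\rfloor\geq r/p-m,
\end{align*}
so $M$ divides $j_1!\cdots j_i!$. Hence $U^i-U^{[i]}$ has coefficients in $M\mathbb{Z}[\frac12]$.

For $B=\sum_{i=0}^mB_iY^i\in\mathcal{B}$ put
\begin{align*}
\Theta(B)=2^r\sum_{i=0}^mB_iU^{[i]}.
\end{align*}
This power series has integer coefficients. As a polynomial it has degree at most $2r$ in $q$, and total degree at most $3mD+mD+r\leq 2r$ in $E_2,E_4,E_6$. So $\Theta$ is an additive map from $\mathcal{B}$ to $\Gamma$.

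The number of monomials in $\mathcal{B}$ exceeds $m\cdot r\cdot(r/500)^3=12r^4$. Hence more than $M^{3r^4}$ elements of $\mathcal{B}$ have all their coefficients in $[0,M^{1/4}]$. By \eqref{eq:index}, two of these have the same image in $\Gamma/M\Gamma$. Their difference $B$ is non-zero, has height at most $M^{1/4}$, and satisfies $\Theta(B)\in M\Gamma$. Since $B(U)-2^{-r}\Theta(B)$ has coefficients in $M\mathbb{Z}[\frac12]$, so does $B(U)$.
\end{proof}

\section{A multiplicity estimate--the proof of Proposition \ref{prop:order}}\label{sec:order}

We have $U_0=a(0)$ and $U_n=z^{-1}nU_{n-1}+a(n)$ for $n\geq 1$. In other words, $V=U$ solves the differential equation
\begin{align}\label{eq:ode}
q\,\theta V=(z-q)V-zF.
\end{align}
We use this equation to eliminate $U$ and reduce to Lemma \ref{lem:nesterenko}. Write $\mathcal{R}=\mathbb{C}[q,E_2,E_4,E_6]$, which is a polynomial ring in four variables, and let $\mathcal{K}\subset\mathbb{C}((q))$ be its field of fractions.

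\begin{lemma}[No rational solution]\label{lem:no solution}
Equation \eqref{eq:ode} has no solution $V\in\mathcal{K}$.
\end{lemma}

\begin{proof}
Let $\mathcal{K}_0=\mathbb{C}(E_2,E_4,E_6)$. This field is stable under $\theta$, and $q$ is transcendental over it. Suppose that $V\in\mathcal{K}=\mathcal{K}_0(q)$ is a solution.

Suppose first that $V$ has a pole of order $\nu\geq 1$ at a monic irreducible polynomial $\phi\in\mathcal{K}_0[q]$ other than $q$. If $\phi\nmid\theta\phi$, then the left-hand side of \eqref{eq:ode} has a pole of order $\nu+1$ at $\phi$, while the right-hand side has a pole of order at most $\nu$. So $\phi\mid\theta\phi$. If $\phi$ has degree $n$, then $\theta\phi$ has degree $n$ and leading coefficient $n$, and therefore $\theta\phi=n\phi$. The only solutions of this equation in $\mathbb{C}((q))$ are the constant multiples of $q^n$. As $q$ is transcendental over $\mathcal{K}_0$, this forces $\phi=q$, which we excluded.

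Thus $V=\sum_jV_jq^j$ with $V_j\in\mathcal{K}_0$, where only finitely many $V_j$ are non-zero. Comparing coefficients in \eqref{eq:ode}, viewed as an identity in $\mathcal{K}_0[q,q^{-1}]$, gives
\begin{align*}
V_j=z^{-1}(\theta+j)V_{j-1}+F\,\mathbf{1}_{j=0}.
\end{align*}
Hence $V_j=0$ for $j<0$, and $V_j=j!\,z^{-j}F_j$ for $j\geq 0$. But $F\neq 0$, so \eqref{eq:Fj} shows that $F_j\neq 0$ for every $j\geq 0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:order}]
Extend the derivation $\partial=q\theta$ from $\mathcal{K}$ to $\mathcal{K}[Y]$ by setting $\partial Y=(z-q)Y-zF$. Then $\partial$ preserves $\mathcal{R}[Y]$ and does not raise the degree in $Y$. It raises the total degree in $q,E_2,E_4,E_6$ by at most $D$, since $D\geq 2$. As $U$ solves \eqref{eq:ode}, every $G\in\mathcal{R}[Y]$ satisfies $(\partial G)(U)=q\theta(G(U))$, and so
\begin{align}\label{eq:order of derivative}
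\ord(\partial G)(U)\geq\ord G(U).
\end{align}

Factor $B=AG_1\cdots G_t$, where $A\in\mathcal{R}$, $t\leq m$, and each $G_i$ is irreducible in $\mathcal{R}[Y]$ and has positive degree in $Y$. Every factor has total degree at most $2r$ in $q,E_2,E_4,E_6$. Lemma \ref{lem:nesterenko} gives $\ord A\ll r^4$. Since $m$ is an absolute constant, it is enough to prove that $\ord G(U)\ll r^4$ for each $G=G_i$, with an absolute implied constant. Let $n\leq m$ be the degree of $G$ in $Y$.

We claim that $G$ does not divide $\partial G$ in $\mathcal{K}[Y]$. If it did, then the monic polynomial $\widetilde G=Y^n+gY^{n-1}+\cdots$ proportional to $G$ would divide $\partial\widetilde G$. Comparing leading coefficients would give $\partial\widetilde G=n(z-q)\widetilde G$. The coefficient of $Y^{n-1}$ in this identity reads
\begin{align*}
-nzF+\partial g+(n-1)(z-q)g=n(z-q)g.
\end{align*}
This says that $V=-g/n$ solves \eqref{eq:ode}, which Lemma \ref{lem:no solution} forbids.

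By Gauss's lemma $G$ is irreducible in $\mathcal{K}[Y]$, so it is coprime to $\partial G$ there. Let $\Omega\in\mathcal{R}$ be the Sylvester determinant of $G$ and $\partial G$, both regarded as polynomials of formal degree $n$ in $Y$. Since $G$ has degree exactly $n$, coprimality gives $\Omega\neq 0$. The total degree of $\Omega$ is at most $2n(2r+D)\leq 6mr$. Moreover, $\Omega$ lies in the ideal of $\mathcal{R}[Y]$ generated by $G$ and $\partial G$. We substitute $Y=U$ and use \eqref{eq:order of derivative} and Lemma \ref{lem:nesterenko} to conclude that
\begin{align*}
\ord G(U)\leq\ord\Omega\leq c\,(6mr)^4,
\end{align*}
as required.
\end{proof}

\end{document}
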